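\documentclass[reqno,10pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vth}{\vartheta}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Non-analytic viscosity for hard potentials]{Non-analyticity of the viscosity for the Boltzmann equation with hard potentials}
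\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When a rarefied gas undergoes a uniform incompressible deformation, kinetic theory gives its viscosity as a formal power series in the deformation rate. The series converges for Maxwell molecules, and Santos, Brey and Dufty found in 1986 that it diverges in the BGK model of sheared hard spheres. We study the nonlinear Boltzmann equation itself for cutoff hard potentials $0<\gamma\le1$, including hard spheres. We prove that the viscosity series has radius of convergence zero for almost every trace-free deformation matrix, and for all planar flows outside a set of capacity zero. This remains true when a thermostat makes the flow steady, a case in which the BGK viscosity is analytic. The cause is a sequence of resonances between the vorticity and the continuous spectrum of the linearized collision operator. We also prove that the series for the distribution function diverges in $L^1$ for every deformation that is not a rigid rotation, simple shear included.
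\end{abstract}

\maketitle

\section{Introduction}

\subsection{Problem}
Consider a rarefied gas with uniform density and temperature and with mean velocity $\alpha Ax$, where $\alpha>0$ and $A$ is a real trace-free $3\times3$ matrix. In the frame of the flow its velocity distribution satisfies
\begin{equation}\label{F-eq}
\pa_tF-\alpha\na_v\cdot(AvF)=Q(F,F).
\end{equation}
Equivalently, $F(t,v-\alpha Ax)$ solves the Boltzmann equation with the body force $\alpha^2A^2x$. This force vanishes for simple shear, and for planar flows it derives from a quadratic potential. We write the collision operator in the symmetric form
\begin{gather*}
Q(f,g)=Q^+(f,g)-\tfrac12\big(f\nu[g]+g\nu[f]\big),\qquad \nu[f]=|\cdot|^\ga*f,\\
Q^+(f,g)(v)=\int_{\R^3}\int_{\mathbb S^2}|v-v_*|^\ga b(\cos\theta)f(v')g(v_*')\,d\sigma dv_*,
\end{gather*}
where $v',v_*'=\frac12(v+v_*)\pm\frac12|v-v_*|\sigma$ and $\theta$ is the angle between $\sigma$ and $v-v_*$. Throughout, we assume
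\begin{equation}\label{ker}
0<\ga\le1,\qquad b\in L^\infty(-1,1)\text{ is even and positive a.e.},\qquad\int_{\mathbb S^2}b\,d\sigma=1.
\end{equation}
Hard spheres correspond to $\ga=1$ and constant $b$.

Duan and Liu \cite{DL} proved that, for small $\alpha$ and data near equilibrium, the Hilbert expansion up to second order describes the large time behavior of \eqref{F-eq}. They also proposed to carry it to higher orders. We address the basic question about the full expansion: does the constitutive law that it produces converge?

\subsection{Normal solution}
A normal solution has the form $F=\beta^{-3}G(\ep,v/\beta)$. Here $\beta^2(t)$ is the temperature, $\ep=\alpha\beta^{-\ga}$ is the reduced deformation rate, and
\begin{equation}\label{norm}
\int_{\R^3}(1,\xi,|\xi|^2)\,G\,d\xi=(1,0,3).
\end{equation}
With the heating rate $H=\beta^{-1-\ga}\beta'$, equation \eqref{F-eq} becomes
\begin{equation}\label{G-eq}
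-\vth H\ep\pa_\ep G-\na_\xi\cdot\big((\ep A+H)\xi\,G\big)=Q(G,G),\qquad H=-\frac\ep3\int_{\R^3}\xi\cdot A\xi\,G\,d\xi,
\end{equation}
with $\vth=\ga$. For $\vth=0$, \eqref{G-eq} is the equation of a steady flow in which a thermostat removes the heat; see \cite{DL2,GS}. We treat both values $\vth\in\{0,\ga\}$ together. If $S=\frac12(A+A^T)\ne0$, the viscosity is
\begin{equation}\label{visc}
\eta(\ep)=\frac{3H(\ep)}{2|S|^2\ep^2}.
\end{equation}

\subsection{Expansion}
Let $\mu=(2\pi)^{-3/2}e^{-|\xi|^2/2}$ and
\[
\CL f=-2Q(\mu,f)=\nu f-\CK f,\qquad\nu=\nu[\mu],\qquad\nu_0=\nu(0).
\]
A function is called microscopic if the three moments in \eqref{norm} vanish. Inserting $G=\sum_{n\ge0}\ep^nG_n$ and $H=\sum_{n\ge2}\ep^nH_n$ into \eqref{G-eq}, with $G_0=\mu$ and $G_n$ microscopic for $n\ge1$, gives
\begin{equation}\label{rec}
\begin{gathered}
\CL G_n=A\xi\cdot\na G_{n-1}+\sum_{k=1}^{n-1}Q(G_k,G_{n-k})+\sum_{k=2}^nH_k\big\{\vth(n-k)+3+\xi\cdot\na\big\}G_{n-k},\\
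H_k=-\frac13\int_{\R^3}\xi\cdot A\xi\,G_{k-1}\,d\xi.
\end{gathered}
\end{equation}
This recursion has a unique solution (Lemma \ref{gev}). Both $G_n$ and $H_n$ are homogeneous polynomials of degree $n$ in $A$, so complex $A$ may be allowed. The coefficient $H_2$ gives the Navier--Stokes viscosity, $H_3$ the Burnett correction, and so on.

Planar flows play a special role. Up to an orthogonal change of coordinates and a factor, every nonzero real planar flow is one of
\[
A_\kappa=\begin{pmatrix}0&1&0\\ \kappa&0&0\\0&0&0\end{pmatrix},\qquad-1\le\kappa\le1.
\]
The values $\kappa=-1,0,1$ give rigid rotation, simple shear and planar extension. To separate vorticity from strain, let $a=(1,\ri,0)$, let $J\xi=(-\xi_2,\xi_1,0)$, and put
\begin{equation}\label{planar}
A=\omega J+p\,aa^T+q\,\bar a\bar a^T,\qquad s=2\ri\omega.
\end{equation}
This matrix is real when $\omega\in\R$ and $q=\bar p$. By invariance under rotations about the third axis, there are formal power series $h_k$ with
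\begin{equation}\label{hk}
\sum_nH_n(A)=\sum_{k\ge1}(pq)^kh_k(s).
\end{equation}
Thus $h_k$ is the response of order $2k$ in the strain, as a function of the vorticity.

\subsection{Main results}

\begin{theorem}\label{th1}
Assume \eqref{ker} and let $\vth\in\{0,\ga\}$. Then
\begin{equation}\label{div}
\limsup_{n\to\infty}|H_n(A)|^{1/n}=\infty
\end{equation}
for Lebesgue almost every real trace-free matrix $A$. Moreover, \eqref{div} holds for $A=A_\kappa$ whenever $\kappa$ lies outside a set of logarithmic capacity zero.
\end{theorem}

For these flows the series of the viscosity, and hence that of the stress tensor, diverges for every $\ep\ne0$. A set of capacity zero has Hausdorff dimension zero. Theorem \ref{th1} is deduced from the following statement, which has no exceptional set.

\begin{theorem}\label{th2}
Assume \eqref{ker} and let $\vth\in\{0,\ga\}$. For every $k\ge2$, the radius of convergence of $h_k$ is positive and at most $\nu_0/(k-1)$.
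\end{theorem}

In the steady case the conclusion applies to the viscosity of actual solutions. Smooth steady states close to $\mu$ were constructed for small $\ep$ in \cite{DL2}. The next statement does not depend on how they are obtained.

\begin{theorem}\label{th3}
Assume \eqref{ker}, let $\vth=0$, and let the real matrix $A$ satisfy \eqref{div}. Let $G^\ep$, for small $\ep>0$, be solutions of \eqref{norm} and \eqref{G-eq} which tend to $\mu$ in the Schwartz space as $\ep\to0$. Then their viscosity \eqref{visc} has an asymptotic expansion to all orders in $\ep$. On no interval $(0,\ep_1)$ does it coincide with a function analytic at $0$.
\end{theorem}

The proof of Theorem \ref{th1} does not identify the exceptional set. In particular, we do not prove that the viscosity series diverges for simple shear itself. For the distribution function we can treat every flow.

\begin{theorem}\label{th4}
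Assume \eqref{ker} and let $\vth\in\{0,\ga\}$. For every real trace-free $A$ with $A+A^T\ne0$,
\[
1-\frac\ga2\le\limsup_{n\to\infty}\frac{\log\|G_n\|_{L^1}}{n\log n}\le1.
\]
\end{theorem}

\subsection{Literature}
The expansions go back to Hilbert \cite{Hi} and to Chapman and Enskog \cite{CC}. Their asymptotic character was studied by Grad \cite{Gr} and Caflisch \cite{Ca}. McLennan \cite{Mc} proved convergence at small wave numbers for the linearized equation. For Maxwell molecules, $\ga=0$, the second moments of \eqref{F-eq} solve a closed linear system, and $H$ is an algebraic function which is analytic at $\ep=0$; see Truesdell \cite{Tr} and \cite{GS,JNV1}. So Theorem \ref{th1} fails for $\ga=0$. For hard potentials the first terms were computed formally by James, Nota and Vel\'azquez \cite{JNV2} and justified by Duan and Liu \cite{DL} and Kepka \cite{Ke}.

The closest earlier work is that of Santos, Brey and Dufty \cite{SBD}. They showed that the shear stress series diverges in the BGK model of hard spheres, where the problem reduces to an ordinary differential equation. The divergence there comes from the term $\vth H\ep\pa_\ep G$. It disappears with a thermostat, since the BGK viscosity is then the same function as for Maxwell molecules \cite{GS}. It also disappears in a kinetic model of inelastic spheres \cite{Sa}. Our mechanism does not use this term, and Theorem \ref{th3} shows that the analyticity of the steady viscosity is an artifact of the BGK model. Other divergence results concern linear kinetic models \cite{KK,Ko} or relativistic relaxation models \cite{DN,He}. We know of no earlier proof that the viscosity series of a uniform incompressible flow diverges for the Boltzmann collision operator.

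\subsection{Strategies and ideas of the proof}
Since the moments do not close, we must locate a singularity in a quantity that cannot be computed. There are four steps.

First, the term of order $p^k$ in $G$ has angular momentum $2k$ and feels the vorticity through $(\CL-ks)^{-1}$. This resolvent is singular when $ks$ meets the continuous spectrum $[\nu_0,\infty)$. The singular part of $h_k$ has the form $[f_k^*,(\CL-ks)^{-1}f_k]$, where $f_k$ and $f_k^*$ solve nonlinear recursions. Both are highest weight vectors for the rotation group, and in that sector the continuous spectrum has multiplicity one. The strength of the singularity is therefore a product of two scalar amplitudes.

Second, we show that neither amplitude vanishes identically by continuing it analytically to $s\to0$. The resonant velocities, given by $\nu(\xi)=ks$, then become complex and approach a complex zero of the collision frequency. There the transport term dominates all nonlocal and nonlinear terms. The amplitudes become explicit multiples of the residue of $G_1$ at that zero.

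Third, this residue is not zero. The reason is that the matrix of $\CL$ in the Sonine basis has nonpositive off-diagonal entries. We derive this from the separation of the center of mass motion, a method developed by Kumar \cite{Ku}.

Finally, a power series that converges along sufficiently many lines converges near the origin. This principle is due to Lelong \cite{Le}, and P\'erez-Marco \cite{PM} used it to prove generic divergence in small divisor problems.

Theorem \ref{th4} has a separate proof. If the $G_n$ grew slowly, a long truncation would be an almost nonnegative approximate solution with a Gaussian tail. But the deformation creates heavier tails. The spreading argument used for this is in the spirit of \cite{PW}.

\subsection{Notations}
We write $\jb x=(1+|x|^2)^{1/2}$, $\|f\|_{L^1_4}=\int\jb\xi^4|f|$ and $\CH=L^2(\mu^{-1}d\xi)$. For $\xi\in\C^3$ we put $\xi^2=\xi_1^2+\xi_2^2+\xi_3^2$, $z=\xi_1+\ri\xi_2$ and $\bar z=\xi_1-\ri\xi_2$. We use the classical facts \cite{Gr} that $\CK$ is compact on $\CH$, and that $\CL$ is self-adjoint and nonnegative on $\nu^{-1}\CH$ with kernel spanned by $\mu,\xi\mu,|\xi|^2\mu$.

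Let $\CV_m$ be the set of functions $z^mg(\xi^2)$. We call $g$ the \emph{profile}. These are the highest weight vectors of weight $m$ for the rotation group. Hence rotation invariant linear operators preserve $\CV_m$, and invariant bilinear operators such as $Q$ map $\CV_m\times\CV_{m'}$ into $\CV_{m+m'}$. By Weyl's theorem, the essential spectrum of $\CL$ on $\CH\cap\CV_m$ is $[\nu_0,\infty)$.

\subsection{Organization of the paper}
Section \ref{sec-k} studies the collision operator at complex velocities, and Section \ref{sec-p} shows that $G_1$ has a pole. Theorems \ref{th1} and \ref{th2} are proved in Section \ref{sec-r}, Theorem \ref{th3} in Section \ref{sec-s}, and Theorem \ref{th4} in Section \ref{sec-d}. The Appendix contains auxiliary lemmas.

\section{Estimates for $\CK$ with complex velocity}\label{sec-k}

For $\rho>0$ let $\CT_\rho=\{x+\ri y\in\C^3:|y|<\rho\}$. Its image under $\xi\mapsto\xi^2$ is the parabolic region
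\[
\Pi_\rho=\{w\in\C:\ \re w>-\rho^2+(\operatorname{Im}w)^2/4\rho^2\}.
\]
From the formula
\begin{equation}\label{bern}
|u|^\ga=c_\ga\int_0^\infty(1-e^{-t|u|^2/2})\,t^{-1-\ga/2}dt
\end{equation}
we get $\nu(\xi)=N(\xi^2)$, where
\[
N(w)=c_\ga\int_0^\infty\Big(1-(1+t)^{-3/2}e^{-\frac{tw}{2(1+t)}}\Big)t^{-1-\ga/2}dt.
\]
The function $N$ is entire, maps $\R$ onto $\R$ with $N'>0$, and satisfies
\begin{equation}\label{reN}
\re N(w)\ge N(\re w).
\end{equation}
For real $\la$ define $w_\la\in\R$ by $N(w_\la)=\la$, and set $\rho(\la)=\max(-w_\la,0)^{1/2}$ and $\rho_*=\rho(0)>0$. For complex $\la$ near $0$, $w_\la$ denotes the local inverse of $N$.

By \eqref{reN}, the zeros of $N-\la$ in $\overline\Pi_{\rho_*}$ lie in a compact set, and the simple zero $w_\la$ is the only one in $\overline\Pi_{\rho(\la)}$. Here $\overline\Pi_0=[0,\infty)$. For $\la>0$ we call $\rho\in(\rho(\la),\rho_*)$ \emph{admissible} if $w_\la$ is the only zero of $N-\la$ in $\overline\Pi_\rho$. All $\rho$ close to $\rho(\la)$ are admissible, and admissibility persists under small real changes of $\la$. If $\la$ is small, every $\rho\in(\rho(\la),\rho_*)$ is admissible.

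For $\xi=x+\ri y\in\CT_{\rho_*}$ we have $|\nu(\xi)|\le C\jb x^\ga$ and
\[
|\nu(\xi)|\ge c\min(1,|\xi^2+\rho_*^2|),\qquad|\xi^2+\rho_*^2|\ge\max\big(|x|^2+\rho_*^2-|y|^2,\,2|x\cdot y|\big).
\]
Since $(|x|^2+|x_1|)^{-1}$ is locally in $L^{5/3}(\R^3)$, it follows that, uniformly in $|y|<\rho_*$,
\begin{equation}\label{invnu}
1/\nu(\cdot+\ri y)\ \text{ is bounded in $L^{5/3}(|x|\le1)$ and in $L^\infty(|x|\ge1)$}.
\end{equation}

For $0<\rho\le\rho_*$ and $d\ge0$ put
\[
W_d(x)=\jb x^de^{-3|x|^2/8},\qquad\|F\|_{\rho,d}=\sup_{x+\ri y\in\CT_\rho}\frac{|F(x+\ri y)|}{W_d(x)}.
\]
Let $X_{\rho,d}$ be the Banach space of functions holomorphic in $\CT_\rho$, continuous on its closure, and $o(W_d(x))$ as $|x|\to\infty$ uniformly in $y$. It embeds in $\CH$. A holomorphic function with finite norm $\|\cdot\|_{\rho,d}$ belongs to $X_{\rho',d+1}$ for $\rho'<\rho$. Let $X^m_{\rho,d}=X_{\rho,d}\cap\CV_m$. The profile of $F\in X^m_{\rho,d}$ is $w^{-m/2}F(\sqrt w,0,0)$. It is holomorphic in $\Pi_\rho$ and continuous on $\overline\Pi_\rho$.

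We use Carleman's representation \cite{Vi},
\begin{equation}\label{carl}
Q^+(f,g)(\xi)=4\int_{\R^3}\frac{f(\xi+u)}{|u|}\int_{u^\perp}(|u|^2+|v|^2)^{\frac{\ga-1}2}\,b\Big(\frac{|v|^2-|u|^2}{|v|^2+|u|^2}\Big)g(\xi+v)\,dv\,du.
\end{equation}
Keeping $u$ and $v$ real, this formula extends $Q^+$ holomorphically to tubes. The same holds for $\nu[f](\xi)=\int|u|^\ga f(\xi+u)du$.

\begin{proposition}\label{Kest}
The operator $\CK\nu^{-1}$ is compact on $X_{\rho,d}$ for $0<\rho\le\rho_*$. For every $\de>0$ there is $C_{\de,d}$, independent of $\rho$, such that
\begin{equation}\label{K}
\|\CK F\|_{\rho,d}\le\de\|\nu F\|_{\rho,d}+C_{\de,d}\|F\|_{L^1(\R^3)}\qquad\text{if }\nu F\in X_{\rho,d}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{carl}, $\CK F(\xi)=\int\mathbf k(\xi,u)F(\xi+u)du$, where $\mathbf k$ is entire in $\xi$ and continuous for $u\ne0$. To see the continuity, rescale $v$ by $|u|$. With $\hat u=u/|u|$ we have
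\begin{equation}\label{kbd}
|\mathbf k(x+\ri y,u)|\le C|u|^{-1}e^{-(x\cdot\hat u)^2/2}+C|u|^\ga e^{-|x|^2/2}.
\end{equation}
The quadratic form $\frac12t^2+\frac34tr+\frac38r^2$ is positive definite, so
\[
|\mathbf k(x+\ri y,u)|\,\frac{W_d(x+u)}{W_d(x)}\le\frac C{|u|}e^{-c|u|^2-c(x\cdot\hat u)^2}.
\]
The norm of the right side in $L^1\cap L^{5/2}(du)$ tends to zero as $|x|\to\infty$. The contribution of small and of large $|u|$ to this norm is uniformly small. By \eqref{invnu} and H\"older's inequality, we may thus replace $\mathbf k$ by a continuous kernel $\tilde{\mathbf k}$ with compact support in $(x,u)$, with an error at most $\frac\de2\|\nu F\|_{\rho,d}$.

Let $\chi$ be a narrow Gaussian of mass one. Replacing $F$ by $\chi*F$ in the remaining integral produces an error at most
\[
C\|\tilde{\mathbf k}-\chi*_u\tilde{\mathbf k}\|_{L^\infty}\sup_y\|F(\cdot+\ri y)\|_{L^1}\le\tfrac\de2\|\nu F\|_{\rho,d}.
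\]
By Cauchy's theorem, $\chi*F(\xi)=\int_{\R^3}\chi(\xi-x')F(x')dx'$. This is bounded on the tube by $C\|F\|_{L^1}$, which proves \eqref{K}. The approximating operators produce continuous functions with compact support on $\overline\CT_\rho$, and they are compact by the Arzel\`a--Ascoli theorem. Hence $\CK\nu^{-1}$ maps into $X_{\rho,d}$ and is compact.
\end{proof}

We also need the transpose of $Q$. For $\psi=F'/\mu$ define
\[
Q^*(F)F'=\frac\mu2\iint|\xi-\xi_*|^\ga b\,F(\xi_*)\big\{\psi(\xi')+\psi(\xi_*')-\psi(\xi)-\psi(\xi_*)\big\}\,d\sigma d\xi_*,
\]
with $\xi_*-\xi$ real. Then $\int F'Q(F,U)\mu^{-1}=\int U\,Q^*(F)F'\,\mu^{-1}$.

\begin{lemma}\label{bil}
For holomorphic $F,F'$ and $\rho'<\rho\le\rho_*$, with constants independent of the radii,
\begin{gather*}
\|Q(F,F')\|_{\rho,2d+2}+\|Q^*(F)F'\|_{\rho,2d+2}\le C\big(\|\nu F\|_{\rho,d}\|F'\|_{\rho,d}+\|F\|_{\rho,d}\|\nu F'\|_{\rho,d}\big),\\
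\|\na F\|_{\rho',d+1}\le C(\rho-\rho')^{-1}\|F\|_{\rho,d}.
\end{gather*}
\end{lemma}

\begin{proof}
For $u\perp v$ we have $|x+u|^2+|x+v|^2=|x|^2+|x+u+v|^2$. Hence $W_d(x+u)W_d(x+v)\le W_{2d}(x)W_{2d}(x+u+v)$. Integrating in $v$ in \eqref{carl} and using \eqref{invnu}, we get
\[
\frac{|Q^+(F,F')(\xi)|}{\|\nu F\|_{\rho,d}\|F'\|_{\rho,d}}\le CW_{2d}(x)\int\frac{e^{-c(x\cdot\hat u+|u|)^2}}{|u|\,|\nu(\xi+u)|}du\le CW_{2d+1}(x).
\]
By \eqref{invnu} again, $|\nu[F]|\le C\jb x\|\nu F\|_{\rho,d}$, which handles the loss terms. In $Q^*$, each of the four values of $\psi$ is bounded by $C\|F'\|_{\rho,d}\jb x^d\jb{x_*}^de^{(|x|^2+|x_*|^2)/8}$, and \eqref{invnu} applies to the integral in $x_*$. The last estimate is Cauchy's inequality on discs of radius $c(\rho-\rho')/\jb x$.
\end{proof}

Set $\CM(\la)=(\CL-\la)\nu^{-1}=1-\la/\nu-\CK\nu^{-1}$. Eigenvalues of $\CL$ always refer to $\CH$. They form a countable set.

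\begin{lemma}\label{fred}
Let $0<\rho<\rho_*$.
\begin{enumerate}
\item[(a)] The operator $\nu(\CL-\la)^{-1}$ is bounded on $X_{\rho,d}$ and meromorphic in $\re\la<N(-\rho^2)$, with poles only at eigenvalues of $\CL$. On microscopic functions it has no pole at $0$.
\item[(b)] If $\rho$ is admissible for $\la>0$, then $\CM(\la)$ is Fredholm of index $-1$ on $X^m_{\rho,d}$. If moreover $\la$ is not an eigenvalue, then $\CM(\la)$ is injective and, for $\rho(\la)<\rho'<\rho$,
\[
\CM(\la)X^m_{\rho,d}=X^m_{\rho,d}\cap\CM(\la)X^m_{\rho',d}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In case (a), multiplication by $1-\la/\nu$ is invertible by \eqref{reN}. So $\CM(\la)$ is Fredholm of index zero, and it is injective unless $\la$ is an eigenvalue. The analytic Fredholm theorem applies, and the inverse agrees with the one in $\CH$. This gives (a).

In case (b), multiplication by $1-\la/\nu$ is injective, and its range consists of the functions whose profile vanishes at $w_\la$. This gives the index. If $\la$ is not an eigenvalue, the ranges for $\rho$ and $\rho'$ are closed hyperplanes. In the displayed identity, the left side is contained in the right side. The right side is a proper subspace of $X^m_{\rho,d}$, because $X^m_{\rho,d}$ is dense in $X^m_{\rho',d}$ by Lemma \ref{dens}. Hence the two sides are equal.
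\end{proof}

\section{The pole of the Navier--Stokes correction}\label{sec-p}

By Proposition \ref{Kest}, $\CM(0)=1-\CK\nu^{-1}$ is Fredholm of index zero on $X^2_{\rho_*,0}$. It is injective because $\CL$ has no kernel in $\CV_2$. Hence $f\mapsto\nu\CL^{-1}f$ is an isomorphism of $X^2_{\rho_*,0}$. Define
\[
\CR(f)=\text{the value at $w=-\rho_*^2$ of the profile of }\nu\CL^{-1}f.
\]
This is a nonzero bounded linear functional on $X^2_{\rho_*,0}$. Let $E_n=z^2\mu\,L_n^{5/2}(\xi^2/2)$, where $L_n^{5/2}$ are the Laguerre polynomials. The $E_n$ form an orthogonal basis of $\CH\cap\CV_2$.

\begin{proposition}\label{pole}
We have $\CR(E_0)>0$.
\end{proposition}

\begin{proof}
Let $\mathcal C$ be the closed cone in $\CH$ of the sums $\sum c_nE_n$ with $c_n\ge0$. By Lemma \ref{sign}, the finite sections of $\CL$ in this basis are positive definite matrices with nonpositive off-diagonal entries. Their inverses therefore have nonnegative entries. The span of the $E_n$ is dense in the form domain, so the Galerkin approximations converge. Thus $\CL^{-1}\mathcal C\subset\mathcal C$.

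We claim that
\begin{equation}\label{pos}
f\in X^2_{\rho_*,0}\ \text{ and }\ \CL^{-1}f\in\mathcal C\quad\Longrightarrow\quad\CR(f)\ge0.
\end{equation}
Write $\CL^{-1}f=\mu\psi=\sum c_nE_n$. For $t>0$, Mehler's formula gives
\[
\int_{\R^3}\psi\big(e^{-t}\xi+\sqrt{1-e^{-2t}}\,x\big)\mu(x)\,dx=z^2\sum_ne^{-(2n+2)t}c_nL_n^{5/2}(\xi^2/2).
\]
Both sides are holomorphic in $\CT_{\rho_*}$, and the left side tends to $\psi(\xi)$ as $t\to0$. Since $L_n^{5/2}>0$ on $(-\infty,0]$, the profile of $\psi$ is nonnegative on $(-\rho_*^2,0)$. As $N>0$ on this interval, \eqref{pos} follows. In particular $\CR(E_n)\ge0$ for all $n$.

By the strict inequality in Lemma \ref{sign}, there are $c>0$ and $a_n>0$ with $E_0-c\,\CL E_0=\sum_{n\ge1}a_nE_n$. For each $n\ge1$ we then have
\[
\CL^{-1}(E_0-a_nE_n)=cE_0+\sum_{n'\ge1,\ n'\ne n}a_{n'}\CL^{-1}E_{n'}\in\mathcal C.
\]
So $\CR(E_0)\ge a_n\CR(E_n)\ge0$ by \eqref{pos}. If $\CR(E_0)=0$, then $\CR$ vanishes on all $E_n$, and hence identically by Lemma \ref{dens}. This is a contradiction.
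\end{proof}

\section{Resonances and divergence of the viscosity series}\label{sec-r}

\subsection{The singular part of $h_k$}
Let $A$ be given by \eqref{planar}. Then $\xi\cdot A\xi=pz^2+q\bar z^2$ and $A\xi\cdot\na=\omega\pa_\phi+pT_++qT_-$, where
\[
\pa_\phi=\xi_1\pa_2-\xi_2\pa_1,\qquad T_+=z(\pa_1+\ri\pa_2),\qquad T_-=\bar z(\pa_1-\ri\pa_2).
\]
Note that $T_+(z^mg(\xi^2))=2z^{m+2}g'(\xi^2)$. Write $\sum_nG_n=\sum_{j,l\ge0}p^jq^lG_{jl}(s)$. Then $G_{00}=\mu$ and $\omega\pa_\phi G_{jl}=(j-l)sG_{jl}$, and \eqref{rec} becomes
\begin{equation}\label{Gjl}
\begin{split}
(\CL-(j-l)s)G_{jl}={}&T_+G_{j-1,l}+T_-G_{j,l-1}+{\sum}'Q(G_{j'l'},G_{j-j',l-l'})\\
&+\sum_{m\ge1}h_m\big\{\vth(j+l-2m+s\pa_s)+3+\xi\cdot\na\big\}G_{j-m,l-m},
\end{split}
\end{equation}
with
\[
-3h_m=\int(z^2G_{m-1,m}+\bar z^2G_{m,m-1})\,d\xi.
\]
Terms with a negative index are zero, and the primed sum omits the terms containing $G_{00}$. The right side of \eqref{Gjl} is microscopic. By Lemmas \ref{bil} and \ref{fred}(a) and induction on $j+l$, this system defines functions $G_{jl}$ that are holomorphic near $s=0$ with values in some $X_{\rho,d}$. By uniqueness, their Taylor series are the formal ones. In particular each $h_k$ has a positive radius of convergence.

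Fix $k\ge2$ and let
\[
\Sigma=\{s\in\C:\ -\nu_0/k<\re s<\nu_0/(k-1)\}.
\]
Call a function of $s$ \emph{regular} if near each point of $\Sigma$ it is meromorphic with values in $\C$ or in some $X_{\rho,d}$. For $-k\le j-l\le k-1$ and $s\in\Sigma$ we have $\re(j-l)s<\nu_0$. So the same induction, with small $\rho$, shows that $G_{jl}$ is regular for $j\le k-1$ and $l\le k$. It also shows that $h_m$ is regular for $m\le k-1$.

Put $\vp_j=G_{j0}\in\CV_{2j}$, so that
\begin{equation}\label{phi}
(\CL-js)\vp_j=f_j,\qquad f_1=-E_0,\qquad f_j=T_+\vp_{j-1}+\sum_{l=1}^{j-1}Q(\vp_l,\vp_{j-l}).
\end{equation}
Define $\Psi_j\in\CV_{2j}$ by the dual recursion
\begin{equation}\label{psi}
(\CL-js)\Psi_j=f_j^*,\qquad f_1^*=E_0,\qquad f_j^*=-(T_++z^2)\Psi_{j-1}+2\sum_{l=1}^{j-1}Q^*(\vp_l(-s))\Psi_{j-l}.
\end{equation}
Then $f_k$ and $f_k^*$ are regular. More precisely, let $I=(0,\nu_0/(k-1))$. There is $d=d(k)$ such that, if $s_0\in I$ and $\rho<\rho((k-1)s_0)$, both functions are meromorphic near $s_0$ with values in $X^{2k}_{\rho,d}$. They have no poles in $I$ outside the countable set
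\[
Z=\{s\in I:\ js\text{ is an eigenvalue of $\CL$ for some }1\le j\le k\}.
\]
Introduce the symmetric bilinear form
\[
[F,F']=\int F(\xi_1,-\xi_2,\xi_3)F'(\xi)\,\mu^{-1}d\xi.
\]
The operator $\CL$ is symmetric for this form.

\begin{lemma}\label{sing}
Near $s=0$, the function $-3h_k$ differs from
\[
\Phi(s)=[f_k^*(s),(\CL-ks)^{-1}f_k(s)]
\]
by a regular function.
\end{lemma}

\begin{proof}
Let $U_j=G_{k,k-j}$ for $1\le j\le k$, so that $U_k=\vp_k$. For $j\le k-1$, \eqref{Gjl} reads
\[
(\CL-js)U_j=T_-U_{j+1}+2\sum_{l=1}^{k-j}Q(G_{0l},U_{j+l})+r_j,
\]
where $r_j$ is regular. The reflection $\xi_2\to-\xi_2$ exchanges $T_+$ with $T_-$, and $G_{0l}(s)$ with $\vp_l(-s)$. Also $\mu T_+(\Psi/\mu)=(T_++z^2)\Psi$. Therefore
\[
[\Psi,T_-U]=-[(T_++z^2)\Psi,U],\qquad[\Psi,Q(G_{0l},U)]=[Q^*(\vp_l(-s))\Psi,U].
\]
Pair the equation for $U_j$ with $\Psi_j$ and sum over $j$. By \eqref{psi},
\[
\sum_{j=1}^{k-1}[f_j^*,U_j]=\sum_{j=2}^k[f_j^*,U_j]+\sum_{j=1}^{k-1}[\Psi_j,r_j].
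\]
Thus $\int\bar z^2G_{k,k-1}=[f_1^*,U_1]$ differs from $[f_k^*,U_k]=\Phi$ by a regular function. The other term $\int z^2G_{k-1,k}$ of $-3h_k$ is regular.
\end{proof}

\subsection{The limit $s\to0$}

\begin{lemma}\label{small}
For all small $s>0$ and $\rho=\rho((k-\frac12)s)$, neither $f_k(s)$ nor $f_k^*(s)$ belongs to $\CM(ks)X^{2k}_{\rho,d}$.
\end{lemma}

\begin{proof}
For fixed $t>0$ let $\|\cdot\|_{(t)}$ denote the norm on the tube of radius $\rho(ts)$. The weight index may grow at each of the finitely many steps, and $d(k)$ is chosen large enough. On this tube $\re\nu\ge ts$. Moreover $\rho(ts)-\rho(t's)\ge cs$ for $t<t'$.

\medskip\noindent\emph{Step 1. Bounds.}
If $t>j$, then $|\nu|\le C|\nu\mp js|$ on the tube. So \eqref{K} shows that a solution of $(\CL\mp js)\vp=f$ satisfies
\begin{equation}\label{apr}
\|\nu\vp\|_{(t)}\le C\big(\|f\|_{(t)}+\|\vp\|_{L^1}\big),\qquad\|\vp\|_{(t)}\le Cs^{-1}\|\nu\vp\|_{(t)}.
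\end{equation}
The $L^1(\R^3)$ norms of $\vp_j(\pm s)$ and $\Psi_j(s)$ stay bounded, since these functions are holomorphic at $s=0$. By Lemma \ref{bil} and induction on $j$ we obtain
\[
\|f_j\|_{(t)}=O(s^{2-2j})\quad(t>j-1),\qquad\|\nu\vp_j\|_{(t)}=O(s^{2-2j})\quad(t>j).
\]
The same bounds hold for $\vp_j(-s)$, $f_j^*$ and $\Psi_j$. Indeed, $\vp_{j-1}$ is $O(s^{3-2j})$ and $T_+$ costs a factor $s^{-1}$. The bilinear terms in \eqref{phi} and \eqref{psi}, and the term $z^2\Psi_{j-1}$, are only $O(s^{3-2j})$.

Now \eqref{K} gives $\|\CK\vp_j\|_{(t)}=o(s^{2-2j})$ for $j\ge2$. It also gives $\|\CK(\vp_1(s)-\vp_1(0))\|_{(t)}=o(1)$. Consequently
\begin{equation}\label{lead}
\begin{gathered}
(\nu-s)\vp_1=-\nu\CL^{-1}E_0+o(1),\\
(\nu-js)\vp_j=T_+\vp_{j-1}+o(s^{2-2j})\quad(j\ge2),\qquad f_k=T_+\vp_{k-1}+o(s^{2-2k}).
\end{gathered}
\end{equation}
These hold in $\|\cdot\|_{(t)}$ for $t>1$, $t>j$ and $t>k-1$, respectively. The same formulas hold for $\Psi_j$ and $f_k^*$, with the signs of the right sides reversed.

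\medskip\noindent\emph{Step 2. The scaling limit.}
Let $g_j$ be the profile of $\vp_j$. If $\zeta$ lies in a compact subset of $\{\re\zeta>t\}$ and $s$ is small, then $w_{\zeta s}\in\Pi_{\rho(ts)}$. By \eqref{lead} and induction, $s^{2j-1}g_j(w_{\zeta s})$ converges locally uniformly in $\re\zeta>j$ to the function $\Gamma_j$ given by
\[
\Gamma_1(\zeta)=-\frac{\CR(E_0)}{\zeta-1},\qquad\Gamma_j(\zeta)=\frac{c_*\Gamma_{j-1}'(\zeta)}{\zeta-j},\qquad c_*=2N'(-\rho_*^2)>0.
\]
By Proposition \ref{pole} and the Leibniz rule, $(-1)^{j+n}\Gamma_j^{(n)}>0$ on $(j,\infty)$ for all $n\ge0$. Hence the profile of $f_k$ at $w_{ks}$ equals
\begin{equation}\label{amp}
s^{2-2k}\big(c_*\Gamma_{k-1}'(k)+o(1)\big),\qquad\Gamma_{k-1}'(k)\ne0.
\end{equation}
The same is true for $f_k^*$, up to sign.

\medskip\noindent\emph{Step 3. Conclusion.}
Let $t=k-\frac12$, and suppose that $f_k=(\CL-ks)\vp$ with $\nu\vp\in X^{2k}_{\rho,d}$ for arbitrarily small $s$. Then $\vp=\vp_k(s)$ on $\R^3$, so $\|\vp\|_{L^1}=O(1)$. Put $U=(\nu-ks)\vp=f_k+\CK\vp$.

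Where $|\nu-ks|\ge s/4$ we have $|\nu\vp|\le C|U|$. The rest of the tube corresponds to the set $\{w_{\zeta s}:|\zeta-k|<\frac14\}$, whose closure lies in $\Pi_\rho$. There we apply the maximum principle to the profile of $\nu\vp$. This gives $\|\nu\vp\|_{(t)}\le C\|U\|_{(t)}$, uniformly in $s$. By \eqref{K}, $\|\CK\vp\|_{(t)}=o(s^{2-2k})$. But the profile of $U$ vanishes at $w_{ks}$, which contradicts \eqref{amp}. The proof for $f_k^*$ is the same.
\end{proof}

\subsection{Proof of Theorem \ref{th2}}
\emph{Step 1. The amplitudes.}
Let $s_0\in I$. Choose $\rho<\rho((k-1)s_0)$ admissible for $ks_0$, and write $X=X^{2k}_{\rho,d}$. On a small disc $D$ centered at $s_0$, the operator $\CM(ks)$ is Fredholm of index $-1$ on $X$, and $f_k,f_k^*$ are meromorphic with values in $X$. We may assume that $\rho$ is admissible for $ks$ and less than $\rho((k-1)s)$ for all real $s\in D$.

We set up a Grushin problem, as in \cite{SZ}. Take a real $s_1\in D\setminus Z$ and $\chi\in X$ outside the range of $\CM(ks_1)$. The map
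\[
X\times\C\to X,\qquad(U,c)\mapsto\CM(ks)U+c\chi,
\]
is Fredholm of index zero on $D$ and invertible at $s_1$. Its inverse is therefore meromorphic on $D$. So every $F\in X$, which may itself depend meromorphically on $s$, has a decomposition
\begin{equation}\label{gru}
F=(\CL-ks)V_F(s)+c_F(s)\chi,\qquad\nu V_F(s)\in X,
\end{equation}
with $V_F$ and $c_F$ meromorphic on $D$.

We claim that $c_{f_k}\not\equiv0$ and $c_{f_k^*}\not\equiv0$ on $D$. Let $f$ be $f_k$ or $f_k^*$. Call $s\in I\setminus Z$ \emph{solvable} if $f(s)\in\CM(ks)X^{2k}_{\rho,d}$ for some admissible $\rho<\rho((k-1)s)$. By Lemma \ref{fred}(b), this does not depend on the choice of $\rho$. Apart from countably many points, a real $s\in D$ is solvable if and only if $c_f(s)=0$. Hence each point of $I$ has a neighborhood in which either countably many points, or all but countably many, are solvable. As $I$ is connected, the same alternative holds throughout $I$. By Lemma \ref{small} it is the first one. This proves the claim.

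\medskip\noindent\emph{Step 2. The cut.}
Now take $s_0\in(\nu_0/k,\nu_0/(k-1))$. For nonreal $s\in D$ put $\mathfrak m(s)=[\chi,(\CL-ks)^{-1}\chi]$. By \eqref{gru} and the symmetry of $\CL$,
\begin{equation}\label{prod}
[F',(\CL-ks)^{-1}F]=[F',V_F]+c_F[V_{F'},\chi]+c_Fc_{F'}\,\mathfrak m(s).
\end{equation}

Suppose that the radius of convergence of $h_k$ exceeds $\nu_0/(k-1)$. The function $\Phi$ is meromorphic on $\Sigma\setminus[\nu_0/k,\infty)$. By Lemma \ref{sing} and analytic continuation, it extends from the two halves of $D\setminus\R$ to a single meromorphic function on $D$, after shrinking $D$. By \eqref{prod} with $F=f_k$ and $F'=f_k^*$, and by Step 1, so does $\mathfrak m$.

Choose a real interval $I'\subset D$ that contains no pole of $\mathfrak m$ or of the inverse used in \eqref{gru}. By \eqref{prod}, $[F,(\CL-ks)^{-1}F]$ extends holomorphically across $I'$ for every fixed $F\in X$. If $F$ has a real profile, then $[F,\cdot]$ is the inner product with $F$ in $\CH$. By Stone's formula, the spectral measure of $F$ vanishes on $kI'$. Such functions $F$ span a dense subspace of $\CH\cap\CV_{2k}$, so $kI'$ does not meet the spectrum of $\CL$ on that space. This is impossible, since $kI'\subset[\nu_0,\infty)$.\qed

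\subsection{Proof of Theorem \ref{th1}}
We use the Bernstein--Walsh inequality in the following form \cite{Kl}. If a compact set $K\subset\C^r$ is not pluripolar, there is $C$ such that
\[
\sup_{|x|\le1}|P(x)|\le C^{\deg P}\sup_K|P|
\]
for all polynomials $P$. Subsets of $\R^r$ of positive measure are not pluripolar. For $r=1$, the same is true of sets of positive logarithmic capacity.

The set where \eqref{div} fails is a countable union of compact sets, on each of which $|H_n|\le M^n$ for some $M$ and all $n$. If it has positive measure, then $|H_n|\le C^n$ on the unit ball of the complex trace-free matrices. If \eqref{div} fails for a set of $\kappa$ of positive capacity, then the coefficients of the polynomial $\kappa\mapsto H_n(A_\kappa)$ are bounded by $C^n$.

In either case, $\sum_nH_n$ converges near the origin of the complex plane of matrices whose only nonzero entries are $A_{12}$ and $A_{21}$. These are the matrices \eqref{planar} with $q=-p$. So the series $\sum_k(-p^2)^kh_k(s)$ converges in a bidisc, and the radii of convergence of the $h_k$ have a positive lower bound. This contradicts Theorem \ref{th2}.\qed

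\section{Steady states}\label{sec-s}

\begin{lemma}\label{L1}
Every microscopic Schwartz function $F$ satisfies $\|\nu F\|_{L^1_4}\le C\|\CL F\|_{L^1_4}$.
\end{lemma}

\begin{proof}
We use Caflisch's decomposition \cite{Ca}. Let $\CL_R=\nu-\CK\mathbf 1_{|\xi|>R}$. For large $R$, the operator $\CK\mathbf 1_{|\xi|>R}\,\nu^{-1}$ has norm less than one on $L^1_4$, by \eqref{povz}, and on $\CH$, by compactness. So $\nu\CL_R^{-1}$ is bounded on both spaces. By \eqref{kbd}, $\CK\mathbf 1_{|\xi|\le R}$ is bounded from $L^1$ to $\CH$.

Put $F_1=\CL_R^{-1}\CL F$ and $F_2=F-F_1$. Then $\CL_RF_2=\CK\mathbf 1_{|\xi|\le R}F$, so $\nu F_2\in\CH$. Also $\CL F_2=\CK\mathbf 1_{|\xi|\le R}F_1$, and the moments of $F_2$ in \eqref{norm} are those of $-F_1$. The spectral gap of $\CL$ gives $\|\nu F_2\|_\CH\le C\|F_1\|_{L^1_4}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Let $G^{[n]}$ and $H^{[n]}$ be the series truncated at order $n$. Let $H^\ep$ be the heating rate of $G^\ep$, and put $F=G^\ep-G^{[n]}$. Then $F$ is microscopic and tends to zero in the Schwartz space. It satisfies
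\[
\CL F=\na\cdot\big((\ep A+H^\ep)\xi F\big)+(H^\ep-H^{[n]})\na\cdot(\xi G^{[n]})+Q(F,G^\ep+G^{[n]}-2\mu)+O(\ep^{n+1}).
\]
We have $H^\ep=O(\ep)$ and $|H^\ep-H^{[n]}|\le C\ep\|F\|_{L^1_4}+C\ep^{n+1}$. Also $\|Q(f,g)\|_{L^1_4}\le C\|\nu f\|_{L^1_4}\|\nu g\|_{L^1_4}$. Lemma \ref{L1} and \eqref{interp} give
\[
\|\nu F\|_{L^1_4}\le C\ep\|F\|_{L^1}^{n/(n+1)}+o(1)\|\nu F\|_{L^1_4}+C\ep^{n+1}.
\]
Hence $\|\nu F\|_{L^1_4}=O(\ep^{n+1})$ and $H^\ep=H^{[n]}+O(\ep^{n+1})$ for every $n$. An analytic function agreeing with $H^\ep$ on $(0,\ep_1)$ would have the Taylor series $\sum H_n\ep^n$. This is excluded by \eqref{div}.
\end{proof}

\section{Divergence of the distribution function}\label{sec-d}

We prove Theorem \ref{th4}. The upper bound is contained in Lemma \ref{gev}. Suppose that the lower bound fails. By Lemma \ref{gev} and \eqref{interp}, there is $\varsigma\in(0,1-\ga/2)$ such that
\begin{equation}\label{slow}
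\sup_\xi\jb\xi^{10}\big(|G_l|+|\na G_l|\big)\le(Cl^\varsigma)^l\qquad(l\ge1).
\end{equation}
Let $M\ge1$ be a large constant to be fixed later. For small $\ep_0>0$ put
\[
R=M\ep_0^{-1/(2-\ga)},\qquad n=\lfloor R^2/(100\log R)\rfloor.
\]
All constants $c$, $c_i$, $C$ below are independent of $M$, provided that $\ep_0$ is small depending on $M$.

\medskip\noindent\emph{Step 1. An approximate solution.}
Let $G$ and $H$ now denote the series truncated at order $n$, for $\ep\in[\ep_0,3\ep_0]$. Since $2\varsigma/(2-\ga)<1$, we have $C\ep n^\varsigma\le\ep_0^{c_1}$ for some $c_1>0$. By \eqref{slow},
\[
\sup\jb\xi^{10}|G-\mu|\le C\ep_0,\qquad|H|\le C\ep_0^2,\qquad\nu[G]=(1+O(\ep_0))\nu.
\]
Solve $\dot\ep=-\vth H\ep$ with $\ep(0)=2\ep_0$. Then $\ep(t)\in[\ep_0,3\ep_0]$ for $0\le t\le2t_1$, where $t_1=c\ep_0^{-2}$. With $B=\ep A+H$, the function $G=G(\ep(t),\xi)$ satisfies
\begin{equation}\label{app}
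\pa_tG-\na\cdot(B\xi G)+\nu[G]G=Q^+(G,G)+\mathcal E.
\end{equation}
The error $\mathcal E$ consists of $O(n^2)$ terms whose orders in $\ep$ lie between $n+1$ and $2n$. Using \eqref{slow} and $\log R\le2\log(1/\ep_0)$ for the first estimate, and Lemma \ref{gev} for the second, we obtain
\begin{equation}\label{tail}
\|\mathcal E\|_{L^1_4}\le\ep_0^{c_1n/2}\le e^{-c_2R^2},\qquad\int_{|\xi|\ge R}|G|\le(Cn)^ne^{-R^2/4}\le e^{-R^2/8}.
\end{equation}

\medskip\noindent\emph{Step 2. The negative part.}
Write $G=G_+-G_-$. Given $R_0\ge1$, we have $G\ge\mu/2$ on $\{|\xi|\le R_0\}$ when $\ep_0$ is small. Multiply \eqref{app} by $-|\xi|^4\mathbf 1_{G<0}$ and integrate. Use $Q^+(G,G)\ge-2Q^+(G_+,G_-)$, the bound $\int G_+\le1+C\ep_0$, and \eqref{povz}. This gives
\[
\frac d{dt}\int|\xi|^4G_-\le\int(C-c|\xi|^\ga)|\xi|^4G_-+e^{-c_2R^2}.
\]
Here $G_-$ is supported in $|\xi|\ge R_0$, and $R^2\le M^2\ep_0^{-2}$. Choosing $R_0$ large depending on $M$, we conclude that
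\begin{equation}\label{neg}
\|G_-(t)\|_{L^1_4}\le Ce^{-c_2R^2}\qquad(t_1\le t\le2t_1).
\end{equation}

Let $\mu_0=\frac12\mu\mathbf 1_{|\xi|\le1}\le G_+$. Let $f\ge0$ be the solution, given by the Duhamel series, of
\begin{equation}\label{lin}
\pa_tf-\na\cdot(B\xi f)+\nu[G]f=Q^+(f,\mu_0),\qquad f(t_1)=G_+(t_1).
\end{equation}
This linear evolution preserves positivity. It does not increase the $L^1$ norm, because $\nu[\mu_0]\le\nu[G]$. Moreover $Q^+(G,G)\ge Q^+(G,\mu_0)-2Q^+(G_+,G_-)$. So \eqref{app}, \eqref{tail} and \eqref{neg} give $\|(f-G)_+\|_{L^1}\le Ct_1e^{-c_2R^2}$. Therefore
\begin{equation}\label{up}
\int_{|\xi|\ge R}f(t)\,d\xi\le e^{-R^2/8}+C\ep_0^{-2}e^{-c_2R^2}\qquad(t_1\le t\le2t_1).
\end{equation}

\medskip\noindent\emph{Step 3. Creation of fast particles.}
Equation \eqref{lin} describes a particle that moves by $\dot\xi=-B\xi$ and collides at the rate $\nu[\mu_0]\ge c$ with partners in the unit ball. Its total rate of collision and absorption is $\nu[G]\le C\jb\xi^\ga$.

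The symmetric part of $A$ is nonzero and trace-free, so it has a negative eigenvalue. Hence there are $t_*>0$, a small $\de>0$ and an open cone $\Lambda$ such that $|e^{-t_*A}\xi|\ge(1+4\de)|\xi|$ on $\Lambda$. A collision with deflection angle $\theta$ turns the velocity by $\theta/2$ and multiplies its length by $\cos(\theta/2)$, up to an error $O(1)$. Fix $L$ with $\cos^L(\pi/L)>1-\de/2$.

Recall that $b>0$ a.e. Thus, if $|\xi|\ge R_1$ for a fixed large $R_1$, then $L$ collisions bring $\xi$ into $\Lambda$, with speed between $(1-\de)|\xi|$ and $2|\xi|$, with a probability bounded below.

A \emph{cycle} consists of $L$ such collisions during one unit of time, followed by a flight without collisions of duration $t_*/\ep(t_1)$. We use at most $C\log R$ cycles, whose total duration is much less than $t_1$. During this time $\ep$ varies by a factor $1+o(1)$. So the drift is negligible during the collision phase, and the flight acts as $e^{-t_*A}+o(1)$. A cycle started at speed $r\ge R_1$ therefore multiplies the speed by a factor in $[1+\de,C]$, and it has probability at least $\exp(-Cr^\ga/\ep_0)$.

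At time $t_1$ the mass of $f$ in $\{R_1\le|\xi|\le2R_1\}$ is at least $c$. Repeat cycles until the speed exceeds $R$. The successive values of $r^\ga$ grow geometrically, so their sum is at most $CR^\ga$. The procedure stops at one of at most $C\log R$ fixed times. At one of them,
\[
\int_{|\xi|\ge R}f\,d\xi\ge\frac c{\log R}\exp\big(-CR^\ga/\ep_0\big)=\frac c{\log R}\exp\big(-CM^{\ga-2}R^2\big).
\]
Fix $M$ so large that $CM^{\ga-2}<\frac12\min(c_2,\frac18)$. As $\ep_0\to0$ this contradicts \eqref{up}, and Theorem \ref{th4} is proved.\qed

\section{Appendix}

We first record two standard inequalities. Since $|\xi'|\le|\xi|\cos\frac\theta2+2|\xi_*|$ and $|\xi_*'|\le|\xi|\sin\frac\theta2+2|\xi_*|$, we have the Povzner bound
\begin{equation}\label{povz}
\int_{\mathbb S^2}b\,\big(\jb{\xi'}^4+\jb{\xi_*'}^4\big)d\sigma\le c_b|\xi|^4+C\jb\xi^3\jb{\xi_*}^4,\qquad c_b<1.
\end{equation}
By the Gagliardo--Nirenberg inequality, for each $\de\in(0,1)$ there is a continuous norm $\mathfrak p$ on the Schwartz space with
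\begin{equation}\label{interp}
\sup\jb\xi^{10}\big(|F|+|\na F|\big)\le\|F\|_{L^1}^{1-\de}\,\mathfrak p(F)^\de.
\end{equation}

\begin{lemma}\label{gev}
For every complex trace-free $A$, the recursion \eqref{rec} has unique microscopic solutions $G_n\in\nu^{-1}\CH$. They satisfy $|\pa^\iota G_n|\le C_\iota(Cn)^nW_0$ for all $n\ge1$ and all multi-indices $\iota$.
\end{lemma}

\begin{proof}
Integration by parts shows that the right side of \eqref{rec} is microscopic. The only nonzero contributions are to the energy, and they are $6H_n$ and $-6H_n$. Uniqueness is clear.

Let $Y_d$ be the space of continuous functions on $\R^3$ that are $O(W_d)$. Since $Q^+(W_0,W_0)=W_0\,\nu[W_0]$, the map $Q:Y_0\times Y_0\to Y_\ga$ is bounded. The proof of Proposition \ref{Kest} with $y=0$ shows that $\CK\nu^{-1}$ is compact on $Y_\ga$. Hence $\CL$ is an isomorphism between the microscopic subspaces of $Y_0$ and $Y_\ga$.

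For $\bt=(t_0,t',t'')\in\C\times\C^3\times\C^3$ put $\Theta_\bt\xi=e^{t_0}\exp(t'\times)\xi+t''$. Consider functions $F$ for which $F_\bt=F\circ\Theta_\bt$ extends from real $\bt$ to a bounded holomorphic map of the polydisc of radius $r$ into $Y_0$. Let $|F|_r$ be the supremum of its norm. For small $r_0$ we have $|\mu|_{r_0}<\infty$. We use three facts, for $r'<r\le r_0$.

First, $Q(F,F')_\bt=e^{(3+\ga)t_0}Q(F_\bt,F'_\bt)$. Second, $F_\bt$ is microscopic if $F$ is. For small $r_0$, the operator $-2Q(\mu_\bt,\cdot)$ is a small perturbation of $\CL$, so it has a bounded inverse on microscopic functions which is holomorphic in $\bt$. Third,
\[
|A\xi\cdot\na F|_{r'}+|\xi\cdot\na F|_{r'}\le C(r-r')^{-1}|F|_r.
\]
To see this, put $u=\Theta_\bt\xi-t''$. Any vector $V$ satisfies
\[
(1+|\xi|^2)V=V+e^{-2t_0}\big\{(u\cdot V)u+(u\times V)\times u\big\}.
\]
So a vector $V=O(\jb\xi)$ is a combination of the vectors $\pa_\bt\Theta_\bt\xi$ with bounded coefficients, and Cauchy's inequality in $\bt$ applies.

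Fix $n$ and let $x_l=n^{-l}|G_l|_{r_l}$, where $r_l=r_0(1-l/2n)$ and $0\le l\le n$. Composing \eqref{rec} with $\Theta_\bt$, we obtain the existence of $G_l$ and the bound
\[
x_l\le C\Big(x_{l-1}+\sum_{k=1}^{l-1}x_kx_{l-k}+\sum_{k=2}^lx_{k-1}x_{l-k}\Big),\qquad x_0\le C,
\]
with $C$ independent of $n$. The generating function of the corresponding majorant sequence solves a quadratic equation and is analytic at $0$. So $x_n\le C^n$. The derivative bounds follow from Cauchy's inequality in $t''$.
\end{proof}

\begin{lemma}\label{dens}
The products of $\mu$ with polynomials are dense in $X_{\rho,d}$. The products of $z^m\mu$ with polynomials in $\xi^2$ are dense in $X^m_{\rho,d}$.
\end{lemma}

\begin{proof}
The function $e^{-c\xi^2+u\cdot\xi}\in X_{\rho,d}$ depends holomorphically on $(c,u)$ for $\re c>3/8$ and $u\in\C^3$. Its derivatives at $(\frac12,0)$ are products of $\mu$ with polynomials. By the Hahn--Banach theorem, all these Gaussians lie in the closure of such products.

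Any $F\in X_{\rho,d}$ is the limit of $F_\de=e^{-\de\xi^2}F$ as $\de\to0$. Each $F_\de$ is the limit of $\int_{\R^3}\chi(\xi-x')F_\de(x')dx'$, where $\chi$ is a narrowing Gaussian of mass one. Thanks to the extra decay of $F_\de$, this is a convergent integral of Gaussians in $X_{\rho,d}$. This proves the first statement. For the second, apply the projection onto $\CV_m$. It is bounded because it is a weighted average over rotations.
\end{proof}

\begin{lemma}\label{sign}
We have $(\CL E_n,E_{n'})_\CH\le0$ for $n\ne n'$. The inequality is strict if $n'=0$.
\end{lemma}

\begin{proof}
Let $\iota=\ell+\frac12$. We first show that
\begin{equation}\label{Mneg}
M^\ell_{jj'}=\int_0^\infty u^{\ga/2}L_j^\iota(u)L_{j'}^\iota(u)\,u^\iota e^{-u}du<0\qquad(j\ne j').
\end{equation}
By \eqref{bern} and orthogonality, it suffices to show that the integral is positive when $u^{\ga/2}$ is replaced by $e^{-tu}$ with $t>0$. The generating function of these integrals in two variables $r,r'$ is
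\[
\Gamma(\iota+1)\Big[(1+t)\Big(1-\frac{tr}{1+t}\Big)\Big(1-\frac{tr'}{1+t}\Big)-\frac{rr'}{1+t}\Big]^{-\iota-1}.
\]
Expanding in powers of the last term in the bracket, we see that all its Taylor coefficients are positive. This proves \eqref{Mneg}.

Let $\mathsf h_x(\xi)=e^{x\cdot\xi-|x|^2/2}$ for $x\in\R^3$, and let $P_\ell$ be the Legendre polynomials. By their recurrence relation, each $t^iP_\ell(t)$ has nonnegative Legendre coefficients. The part of $\mathsf h_x$ of degree $i$ in $x$ is $e^{-\Delta/2}(x\cdot\xi)^i/i!$. For a solid harmonic $Y_\ell$ of degree $\ell$,
\[
e^{-\Delta/2}(|\xi|^{2n}Y_\ell)=(-2)^nn!\,Y_\ell L_n^{\ell+1/2}(|\xi|^2/2).
\]
Consider a rotation invariant bilinear form $\mathfrak a$ with matrix $\mathfrak a^\ell_{nn'}$ on the functions $Y_\ell L_n^{\ell+1/2}(|\xi|^2/2)$, where $Y_\ell$ is real and normalized. It follows that
\begin{equation}\label{gen}
\mathfrak a(\mathsf h_x,\mathsf h_y)=\sum_{\ell,n,n'}(-1)^{n+n'}c_{\ell nn'}\,\mathfrak a^\ell_{nn'}\,|x|^{2n+\ell}|y|^{2n'+\ell}P_\ell\Big(\frac{x\cdot y}{|x||y|}\Big),
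\end{equation}
with universal constants $c_{\ell nn'}>0$.

Take $\mathfrak a(\phi,\psi)=\int\phi\,\CL(\mu\psi)$. Let $\mathcal B$ be the average over spheres with kernel $b$. On harmonics of degree $\ell$ it acts by a factor $b_\ell\le1$, and $b_2<1$. Put
\[
\mathfrak b(\phi,\psi)=\int|g|^\ga\,\phi^{\rm ev}\,(1-\mathcal B)\psi^{\rm ev}\,\mu(g)\,dg,
\]
where ${\rm ev}$ denotes the even part. The matrix $\mathfrak b^\ell_{jj'}$ is a positive multiple of $(1-b_\ell)M^\ell_{jj'}$ for even $\ell$, and it is zero for odd $\ell$. In the variables $V,g=(\xi\pm\xi_*)/\sqrt2$ we have
\[
\mathsf h_x(\xi)+\mathsf h_x(\xi_*)=2\,\mathsf h_{x/\sqrt2}(V)\,\mathsf h^{\rm ev}_{x/\sqrt2}(g).
\]
Integrating out $V$ in the symmetrized formula for $\mathfrak a$ gives
\[
\mathfrak a(\mathsf h_x,\mathsf h_y)=c\,e^{x\cdot y/2}\,\mathfrak b(\mathsf h_{x/\sqrt2},\mathsf h_{y/\sqrt2}),\qquad c>0.
\]
Expand both sides by \eqref{gen}. Multiplication by $(x\cdot y)^i$ raises the degrees in $|x|$ and $|y|$ equally, and it has nonnegative Legendre coefficients. So $\mathfrak a^2_{nn'}$ is a combination, with nonnegative coefficients, of the numbers $\mathfrak b^\ell_{jj'}$ with $j-j'=n-n'$. By \eqref{Mneg}, it is nonpositive for $n\ne n'$. For $n'=0$ the term $\mathfrak b^2_{n0}<0$ occurs with a positive coefficient. Finally, $(\CL E_n,E_{n'})_\CH$ is a positive multiple of $\mathfrak a^2_{nn'}$.
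\end{proof}

\end{document}
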